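\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bern}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}[1]{\|#1\|_{\mathrm{Lip}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title[Cauchy laws for toral translations on submanifolds]{Cauchy limit laws for the discrepancy\\ of toral translations\\ with frequency on a submanifold}
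\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit distribution of the discrepancy of a Kronecker sequence $(n\alpha)$, relative to a random affine image of a convex polytope, when the frequency $\alpha$ is confined to a submanifold of $\R^d$. After division by $(\log N)^d$, the discrepancy converges to a Cauchy law, whose scale is an explicit invariant of the polytope and does not depend on the submanifold. This extends the theorems of Kesten and of Dolgopyat and Fayad, in which $\alpha$ has a density. The submanifold may be a curve, and no curvature is needed: we only ask for a Diophantine condition, which holds on every nondegenerate submanifold. The law persists, in probability, when either the frequency or the polytope is frozen.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

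Many counting problems in Diophantine approximation come down to measuring how evenly the multiples of a vector $\alpha\in\R^d$ fill the torus $\T^d=\R^d/\Z^d$. For a convex body $Q\subset\R^d$, the defect is recorded by the \emph{discrepancy}
\begin{equation}\label{defD}
D_N(\alpha,Q)=\sum_{n=0}^{N-1}\#\bigl(Q\cap(n\alpha+\Z^d)\bigr)-N\vol(Q).
\end{equation}
For a given $\alpha$ this quantity oscillates with $N$, following the rational approximations to $\alpha$. Kesten~\cite{K1,K2} found that regularity is restored when $\alpha$ is random: for $d=1$ and an interval in random position, $D_N/\log N$ converges to a Cauchy law. Dolgopyat and Fayad~\cite{DF} obtained the same law in every dimension, for randomly tilted boxes and with the normalisation $(\log N)^d$.

In both theorems $\alpha$ has a density on $\R^d$. Our problem is to find what remains when the coordinates of $\alpha$ are tied by relations, as in $\alpha=(s,s^2,\dots,s^d)$. For almost sure statements, this passage to submanifolds is a classical programme, which runs from Mahler and Sprind\v{z}uk to~\cite{KM98,BKM,Ber}. For limit laws it is raised in~\cite[Question~27]{DFsurvey}. That question is worded for shrinking target theorems, and names the higher dimensional Kesten theorem among its motivations. Here we settle the problem for the Cauchy law itself, on all nondegenerate submanifolds and for all convex polytopes. To our knowledge this law was not known on any proper submanifold.

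\subsection{Two special cases}
The general statement, Theorem~\ref{main}, needs some preparation, so we begin with two consequences. Throughout, $d\geq2$. A \emph{random copy} of a polytope is its image under an orientation preserving affine map whose law has a density. The \emph{standard Cauchy law} has density $1/\pi(1+u^2)$. The positive constant $\gamma(P)$ is defined in~\S\ref{secgamma}.

\subsubsection{The moment curve}
\begin{theorem}\label{intro1}
Let $s$ be uniform in $[0,1]$, and let $Q$ be an independent random copy of the cube $P=[0,1]^d$. Then
\[
\frac{D_N\bigl((s,s^2,\dots,s^d),Q\bigr)}{\gamma(P)(\log N)^d}
\]
converges in distribution to the standard Cauchy law.
\end{theorem}

\subsubsection{Freezing one variable}
A smooth submanifold of $\R^d$ is \emph{nondegenerate} if, at almost every point, the partial derivatives of all positive orders of a parametrisation span $\R^d$. This is so for connected analytic submanifolds which lie in no affine hyperplane.

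\begin{theorem}\label{intro2}
Let $\alpha$ have a density on a nondegenerate submanifold of $\R^d$. Let $Q$ be an independent random copy of a convex polytope $P$ with nonempty interior. Then both
\begin{enumerate}
\item the conditional law of $D_N(\alpha,Q)/\gamma(P)(\log N)^d$ given $\alpha$, and
\item its conditional law given $Q$,
\end{enumerate}
converge in probability to the standard Cauchy law.
\end{theorem}

By the second assertion, the single real parameter of a curve is enough to produce the Cauchy law, for most polytopes $Q$.

\subsection{Credits}
The reduction of the discrepancy to a few resonant frequencies, and their description by visits to the cusp of the space of lattices, follow~\cite{DF}. Effective equidistribution is obtained by combining nondivergence with the expansion of a horosphere, as done by Kleinbock and Margulis~\cite{KM12}. The inequality behind our nondivergence estimate is an elementary case of the stability theorem of Richard and Shah~\cite{RS}. Decorrelation by averaging along a well chosen unipotent direction is an idea which we take from~\cite{Ven,BG1}. The flag expansion of the Fourier transform of a polytope is classical (see~\cite{Skr,DLR}), and so is Lindeberg's method of replacing variables one at a time.

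\section{Setting}

We write $\ee(u)=\exp(2\pi iu)$, $|\cdot|$ for Euclidean norms, and $\|u\|$ for the distance from $u\in\R$ to $\Z$. We fix a convex polytope $P\subset\R^d$ with nonempty interior.

\subsection{Copies of the polytope}
We parametrise them as
\[
Q=x+rA^{\mathsf T}P,\qquad (A,r,x)\in\mathcal Q:=\SL_d(\R)\times\R_{>0}\times\T^d,
\]
since \eqref{defD} depends on $x$ only modulo $\Z^d$. Put $\widehat 1_P(\xi)=\int_P\ee(-\xi\cdot y)\,dy$. As a function of $x$ in $L^2(\T^d)$,
\begin{equation}\label{fourier}
D_N(\alpha,Q)=\sum_{k\in\Z^d\smallsetminus\{0\}}r^d\,\widehat 1_P(rAk)\Bigl(\sum_{n=0}^{N-1}\ee(nk\cdot\alpha)\Bigr)\ee(-k\cdot x).
\end{equation}

\subsection{Flags and the constant $\gamma(P)$}\label{secgamma}
A \emph{flag} is a chain of faces $F=(F_0\subset\dots\subset F_d=P)$ with $\dim F_j=j$. Let $v_F$ be its vertex. Its \emph{direction} is the chain $V=(V_1\subset\dots\subset V_d)$ of linear spaces parallel to the $F_j$, and we then write $F\parallel V$. From now on $V$ ranges over the finitely many directions of flags of $P$.

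For each $V$ choose a direct orthonormal basis $\nn_1,\dots,\nn_d$ whose first $j$ vectors span $V_j$. For $F\parallel V$, the outer normal of $F_j$ along $F_{j-1}$ is $\pm\nn_j$. Let $\epsilon(F)$ be the product of these $d$ signs. Let $\T_V$ be the torus of families $\psi=(\psi_F)_{F\parallel V}$ in $\R/\Z$ such that
\[
\sum m_F\psi_F=0\quad\text{for all integers $m_F$ with}\quad\sum m_F=0,\quad\sum m_Fv_F=0 .
\]
It carries its Haar probability $d\psi$. With the periodic Bernoulli function $\bern(u)=\sum_{m\neq0}\ee(mu)/(2\pi im)^{d+1}$, set
\begin{align}
W_V(\theta,\psi)&=\sum_{F\parallel V}\epsilon(F)\bigl(\bern(\theta+\psi_F)-\bern(\psi_F)\bigr),\\
\gamma(P)&=\frac{2^{d-1}\pi}{(d!)^2\,\zeta(d+1)}\sum_V\int_0^1\!\int_{\T_V}|W_V(\theta,\psi)|\,d\psi\,d\theta.\label{defgamma}
\end{align}
This is an affine invariant of $P$. It is positive. Indeed $F_j=P\cap(v_F+V_j)$, so distinct flags of direction $V$ have distinct vertices. The characters $\ee(\psi_F)$ of $\T_V$ are thus distinct, and the first Fourier coefficient of $W_V$ in $\theta$ is not identically zero.

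\subsection{The Diophantine hypothesis}
Let $X$ be the space of unimodular lattices in $\R^{1+d}$, with coordinates numbered from $0$ to $d$. Let $\nu$ be its invariant probability, and $\sys(\Lambda)$ the length of a shortest nonzero vector of $\Lambda$. Define
\[
\Lambda(\alpha)=\{(k\cdot\alpha+p,\,k):(p,k)\in\Z\times\Z^d\},\qquad a_\tau=\diag(e^{d\tau},e^{-\tau},\dots,e^{-\tau}),
\]
and $H_\alpha(\tau)=\sys(a_\tau\Lambda(\alpha))^{-(d+1)}$. Our condition on $\alpha$ is the following.
\begin{equation}\tag{Dio}\label{Dio}
\text{For some $\kappa>0$, one has }\int_0^TH_\alpha(\tau)\,d\tau=O(T^{d-\kappa})\text{ as $T\to\infty$.}
\end{equation}
Note that $H_\alpha\gg1$ by Minkowski's theorem, and that $\log H_\alpha$ is Lipschitz. Hence \eqref{Dio} implies
\begin{equation}\label{pointwise}
H_\alpha(\tau)\ll(1+\tau)^d\qquad(\tau\geq0).
\end{equation}

\subsection{Where the hypothesis holds}
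Condition \eqref{Dio} holds almost everywhere on every nondegenerate submanifold (Proposition~\ref{nondeg}). In particular it holds almost everywhere on $\R^d$. By Fubini's theorem, it then holds almost everywhere on almost every translate of any given submanifold, for instance of a straight line.

\section{Statements}

\subsection{The main theorem, with comments}

\begin{theorem}[Cauchy law on submanifolds]\label{main}
Let $d\geq2$, and let $P\subset\R^d$ be a convex polytope with nonempty interior. Let $M\subset\R^d$ be a $C^2$ submanifold of positive dimension, almost every point of which satisfies \eqref{Dio}. Let $(\alpha_1,\dots,\alpha_n,Q_1,\dots,Q_n)$ have a density on $M^n\times\mathcal Q^n$. Then, as $N\to\infty$, the $n^2$ variables
\[
\frac{D_N(\alpha_i,Q_j)}{\gamma(P)(\log N)^d},\qquad1\leq i,j\leq n,
\]
converge jointly in distribution to independent standard Cauchy variables.
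\end{theorem}

The case $n=1$ is the limit law proper, and contains Theorem~\ref{intro1}. The case $n=2$ says that sharing the frequency, or sharing the polytope, creates no dependence in the limit.

The scale does not depend on $M$. If no two edges of $P$ are parallel, as for a simplex, each direction belongs to exactly two flags, attached to the ends of one edge. Then $\gamma(P)$ is the number of flags of $P$ times a constant depending only on $d$.

\subsection{Context}
For the cube there are $d!$ directions, with $2^d$ flags each, and \eqref{defgamma} reduces to the constant $\boldsymbol\rho$ of~\cite{DF}. When $M$ is open and $n=1$ we thus recover the law found there. The proof in~\cite{DF} rests on a Poisson limit theorem for lattices having a smooth density on $X$; see~\cite{BG2} for related Poisson laws. This input is not available when $\alpha$ moves on a curve.

On submanifolds and fractals, recent work on weighted and multiplicative approximation has produced Khintchine and Gallagher type theorems and counting results~\cite{AG,BDY,CSTY,planar}. These are almost sure statements rather than limit laws. For planar curves, \cite{planar} relies on an effective version of Ratner's theorem in $\SL_3(\R)$. We need no result of that kind. The random copy supplies $d-1$ directions of a $d$-dimensional horospherical subgroup, and any one tangent direction of $M$ supplies the last. This is why neither the dimension nor the curvature of $M$ matters. It is also why our method says nothing about an individual prescribed polytope $Q$.

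It is observed in~\cite[\S1.1]{DF} that there is no limit law when a typical $\alpha$ is fixed and only $x$ is random. This is compatible with Theorem~\ref{intro2}, where the shape of $Q$ is random too, and where the convergence is in probability rather than almost sure.

\subsection{Complements}
\subsubsection{Conditional laws}
Theorem~\ref{intro2} holds for every $M$ as in Theorem~\ref{main}. Indeed, let $\phi_N(\lambda)$ be the conditional characteristic function of the normalised discrepancy given $\alpha$. Applying Theorem~\ref{main} to $(\alpha,Q_1)$ and $(\alpha,Q_2)$, with independent copies $Q_1,Q_2$ of $Q$, gives
\[
\E\,\phi_N(\lambda)\to e^{-|\lambda|},\qquad\E\,|\phi_N(\lambda)|^2\to e^{-2|\lambda|}.
\]
So $\phi_N(\lambda)\to e^{-|\lambda|}$ in $L^2$ for every $\lambda$, which is the first assertion. For the second, use $(\alpha_1,Q)$ and $(\alpha_2,Q)$.

\subsubsection{Some hypothesis on $M$ is needed}
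Suppose that $k\cdot\alpha\in\Z$ on $M$ for some $k\in\Z^d\smallsetminus\{0\}$. For almost every $(A,r)$, the coefficient of index $k$ in \eqref{fourier} has order $N$, while $D_N=O(N)$. So $|D_N|\gg N$ for a positive proportion of the $x$.

\section{Proof of Theorem~\ref{main}}

We treat $n=1$, and give in~\S\ref{several} the few changes required for general $n$.

\subsection{Notations: cells and resonances}

\subsubsection{Localisation}
The set of densities for which the theorem holds is convex and closed in $L^1$. We may therefore assume that $\alpha=f(s)$ for a $C^2$ chart $f$ of $M$, and that the density is a product $w(s,A)w'(r,x)$ of smooth compactly supported probability densities. We put $\omega=(s,A)$, with reference measure Lebesgue times Haar. For real $\delta$, we write $s+\delta$ for the result of adding $\delta$ to the first coordinate of $s$, and $f'$ for the derivative in that coordinate. As $f'\neq0$, the functions
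\[
\beta_V(\omega)=\nn_d\cdot A^{-\mathsf T}f'(s)
\]
vanish only on a closed null set. We may thus also assume that none of them vanishes on the support of $w$.

Fix $\lambda\in\R$ and a small $\eps>0$, and put
\[
\eta=\eps^2,\qquad L=\log N,\qquad K=e^{\sqrt L}.
\]
We take $N$ large. Unless otherwise stated, implied constants and small exponents $c>0$ may depend on $P,f,w,w',\lambda,\eps$, and on nothing else. For $\varphi\colon X\to\mathbf C$, let $\Lip\varphi$ be $\sup|\varphi|$ plus the least $C$ such that $|\varphi(\exp(Y)\Lambda)-\varphi(\Lambda)|\leq C|Y|$ for all $\Lambda$ and all traceless $Y$.

\subsubsection{Cells}
For $t\in\R^d$, put $t_0=-(t_1+\dots+t_d)$ and $g_t=\diag(e^{-t_0},\dots,e^{-t_d})$. A \emph{cell} is a pair $b=(V,t)$ with $t\in\Z^d$ and
\begin{equation}\label{cells}
t_1\geq\eta L,\qquad t_{j+1}-t_j\geq\eta L\quad(1\leq j<d),\qquad t_1+\dots+t_d\leq(1-\eta)L.
\end{equation}
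For each $V$ there are $(\upsilon_\eta+o(1))L^d$ cells, where $\upsilon_\eta\to(d!)^{-2}$ as $\eta\to0$. Let $B_V$ be the rotation with rows $\nn_1,\dots,\nn_d$, and
\[
\Lambda_b(\omega)=g_t\diag(1,B_VA)\,\Lambda(f(s))\in X.
\]
The vector of $\Lambda_b$ attached to $(p,k)$ has coordinates $Y_j=e^{-t_j}y_j$, where
\[
y_0=k\cdot\alpha+p,\qquad y_j=\nn_j\cdot Ak\quad(1\leq j\leq d).
\]
Set $z(Y)=L^dY_0\cdots Y_d=L^dy_0\cdots y_d$, and
\[
\Omega=\{Y:\ 1\leq|Y_j|<e\text{ for }1\leq j\leq d,\ Y_d>0,\ |z(Y)|\leq1/\eps\}.
\]
A \emph{resonance} of $b$ is a primitive $(p,k)\in\Z^{1+d}$ whose vector lies in $\Omega$. A cell having a resonance is \emph{resonant}. The two \emph{levels} of $b$ are
\[
\ell_b=t_d-t_0,\qquad\ell_b^*=t_d+L\ \geq\ \ell_b+\eta L .
\]

\subsubsection{Cut-offs}
Let $t^\circ=(-1,\dots,-1,d)\in\R^d$ and $\sigma=\eta L/(3d+3)$. For a cell $b$, put $t^-=t-\sigma t^\circ$ and $\tau_b=-t_0^-/d\in[0,L]$. Then $t_d^--t_j^-\geq2\eta L/3$ for $0\leq j<d$. Since $\tau_b$ is the mean of $t_1^-,\dots,t_d^-$ and $d\geq2$,
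\begin{equation}\label{taub}
(d+1)\tau_b\leq t_d^--t_0^--\eta L/3=\ell_b-2\eta L/3 .
\end{equation}
Define
\[
\chi_b=\min\bigl(1,\max(0,\,2L\sys(a_{\tau_b}\Lambda(f(s)))-1)\bigr),\qquad I_b=\chi_b\cdot\mathbf 1_{\{b\text{ is resonant}\}}.
\]
The function $\chi_b$ depends only on $s$, with Lipschitz constant $O(e^{(d+1)\tau_b})$.

For $S\subset\Omega$, let $h_S=\max(0,1-L^{d+1}\operatorname{dist}(\cdot,S))$. Let $h$ be the minimum of $1$ and of $L^{d+1}$ times the distance to the complement of $\Omega\cap\{|z|\geq1/L\}$. Then
\begin{equation}\label{volumes}
\int h_\Omega\ll L^{-d},\qquad\int h_{\Omega\cap\{h<1\}}\ll L^{-d-1}.
\end{equation}
In sums and maxima over a lattice, $v$ and $v'$ always denote primitive vectors. Put
\[
\varphi_1(\Lambda)=\max_vh_\Omega(v),\qquad\varphi_2(\Lambda)=\max_{v\neq\pm v'}h_\Omega(v)h_\Omega(v'),\qquad\Xi=\min(1,2-2\varphi_2).
\]
These functions have Lipschitz norm $L^{O(1)}$. By \eqref{siegel}, $\nu(\varphi_1)\ll L^{-d}$ and $\nu(\varphi_2)\ll L^{-2d}$. If $\Xi(\Lambda)\neq0$, then $\Lambda$ has at most one primitive vector in $\Omega$.

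\subsubsection{Flows}
For $u=(u_0,\dots,u_{d-1})$, let $U(u)$ be the unipotent matrix which adds $u_jY_d$ to $Y_j$ for $0\leq j<d$. Changing $s$ into $s+\delta$ multiplies $\Lambda_b$ by a matrix which differs from the identity only in the entries $(0,j)$, $1\leq j\leq d$. These entries are
\begin{equation}\label{motion}
\delta\,e^{t_j-t_0}\bigl(\nn_j\cdot A^{-\mathsf T}f'(s)+O(\delta)\bigr).
\end{equation}
In particular $\Lambda_b$ moves at speed $O(e^{\ell_b})$. Introduce on $\R^d$ the norm
\[
|\xi|_b^2=\sum_{j=1}^de^{2(t_d-t_j)}(\nn_j\cdot\xi)^2\ \geq\ |\xi|^2 .
\]
A \emph{$b$-flow} is one of the following measure preserving flows:
\begin{itemize}
\item[(I)] $T_u(s,A)=(s+ue^{-\ell_b},A)$;
\item[(II)] $T_u(s,A)=(s,\exp(uJ)A)$, where $J=\xi\,\nn_d^{\mathsf T}-\frac1d(\xi\cdot\nn_d)\mathrm{Id}$ for a vector $\xi$ with $|\xi|_b=1$ and $|\xi|\leq K^{-5}$.
\end{itemize}

\subsection{Plan of the proof}
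The dynamics enters through three estimates, valid for all cells $b\neq b'$ and all Lipschitz functions $\varphi$ on $X$. The first is effective equidistribution (Proposition~\ref{propE1}):
\begin{equation}\tag{E1}\label{E1}
\E\bigl[\chi_b\,(\varphi(\Lambda_b)-\nu(\varphi))\bigr]\ll e^{-cL}\Lip\varphi .
\end{equation}
Call a measurable function $Z(\omega)$ \emph{slow for $b$} if $|Z|\leq1$ and if, for some $b$-flow, $|Z\circ T_u-Z|\leq1/K$ on the support of $w$ for $0\leq u\leq K$. The second estimate (Proposition~\ref{propE2}) is that, for such $Z$,
\begin{equation}\tag{E2}\label{E2}
\E\bigl[\chi_b\,Z\,(\varphi(\Lambda_b)-\nu(\varphi))\bigr]\ll K^{-c}\Lip\varphi .
\end{equation}
The third (Proposition~\ref{propE3}) says that resonances do not cluster:
\begin{equation}\tag{E3}\label{E3}
\E[I_b]\ll L^{-d},\qquad\E[I_bI_{b'}]\ll L^{-2d}.
\end{equation}

In the main part we first reduce $D_N$ to a sum over resonances. Averaging over $(r,x)$ turns its characteristic function into a product over cells. We then compare this product with a deterministic one, changing one factor at a time in the order of the levels. The three estimates and the harmonic analysis are postponed to~\S\ref{postponed}.

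\subsection{Proof of Theorem~\ref{main} -- The main argument}

\subsubsection{The typical configuration}\label{typical}
Let $\mathcal G$ be the set of $\omega$ such that
\begin{itemize}
\item[(G1)] $\chi_b=1$ and $\Xi(\Lambda_b)=1$ for every cell $b$;
\item[(G2)] $h=1$ at the vector of every resonance;
\item[(G3)] distinct resonant cells satisfy $|t_i-t_j'|\geq\sqrt L$ for all $1\leq i,j\leq d$.
\end{itemize}
We claim that $\Prob(\mathcal G)\to1$. By \eqref{pointwise}, for almost every $s$, all the $\chi_b$ equal $1$ once $N$ is large. In particular
\begin{equation}\label{chione}
\max_b\E[1-\chi_b]\to0 .
\end{equation}
By \eqref{E1} for $\varphi_2$, the event $\{\chi_b=1,\ \Xi(\Lambda_b)<1\}$ has probability $O(L^{-2d})$. Summing over $b$ settles (G1). For $S\subset\Omega$, \eqref{E1} for $\max_vh_S(v)$ and \eqref{siegel} give
\begin{equation}\label{hitS}
\Prob(\chi_b=1\text{ and $\Lambda_b$ has a primitive vector in }S)\leq\int h_S+O(e^{-cL}).
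\end{equation}
With \eqref{volumes}, this settles (G2). Only $O(L^{2d-1/2})$ pairs of cells violate the inequalities in (G3), so \eqref{E3} settles (G3).

Moreover the number of resonances is bounded in probability, by (G1) and \eqref{E3}. So is the maximum of $1/|z|$ over the resonances, by \eqref{hitS} for $S=\Omega\cap\{|z|\leq\delta\}$ with $\delta$ small.

\subsubsection{Reduction to the resonances}\label{reduction}
To a resonance $(p,k)$ of a cell $(V,t)$ we attach, besides $z$, the phases
\[
\theta=Nk\cdot\alpha,\qquad\psi_F=-k\cdot x-rAk\cdot v_F\quad(F\parallel V),
\]
taken modulo $1$. Note that $\psi\in\T_V$. On $\mathcal G$, let $R$ be the sum of $W_V(\theta,\psi)/z$ over all resonances, and let $R=0$ elsewhere. We show that for $\delta>0$
\begin{equation}\label{approx}
\limsup_{N\to\infty}\Prob\bigl(|(-1)^dL^{-d}D_N-R|>\delta\bigr)\leq C\eps(1+\delta^{-2}),
\end{equation}
with $C$ independent of $\eps$ and $\delta$.

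Let $\rho_j$ be the length of the projection of $Ak$ to $V_j$, and
\[
S_V(k)=\frac{\min(N,\|k\cdot\alpha\|^{-1})}{(1+\rho_1)\cdots(1+\rho_d)} .
\]
By Lemma~\ref{lemfourier}, the coefficient of index $k$ in \eqref{fourier} is $O(\max_VS_V(k))$, uniformly in $\eps$. Call $(k,V)$ \emph{large} if $S_V(k)>2\eps L^d$, and \emph{regular} if
\[
\rho_1\geq N^{2\eta},\qquad\rho_{j+1}\geq N^{2\eta}\rho_j\quad(1\leq j<d),\qquad\|k\cdot\alpha\|\geq N^{2\eta-1}.
\]
By \eqref{trunc2}, and Fatou's lemma in the variable $s$, all large pairs are regular outside an event of probability at most $C\eps+o(1)$. Assume that this is the case, and that $\omega\in\mathcal G$.

Let $(k,V)$ be large. Choose $p$ with $|k\cdot\alpha+p|=\|k\cdot\alpha\|$, and write $(p,k)=m(p_0,k_0)$ with $(p_0,k_0)$ primitive and $\nn_d\cdot Ak_0>0$. Then $S_V(k_0)\geq S_V(k)$, so $(k_0,V)$ is large and regular too. For a regular pair, $S_V=(1+o(1))/|y_0\cdots y_d|$. Hence $|z|\leq1/\eps$ for both $k$ and $k_0$. The integers $t_j=\lfloor\log|\nn_j\cdot Ak_0|\rfloor$ satisfy \eqref{cells}; for the last inequality there, use $|y_1\cdots y_d|\leq1/|y_0|\leq N^{1-2\eta}$. Thus $(p_0,k_0)$ is a resonance. By (G2) it has $|z|\geq1/L$, whence $|m|^{d+1}\leq L/\eps$.

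So every large frequency belongs to the set of the $mk$, where $(p,k)$ is a resonance and $1\leq|m|\leq L$. By (G1) and (G3), these multiples are pairwise distinct. By Parseval's identity in $x$, \eqref{trunc1}, Chebyshev's inequality and again Fatou's lemma, the other frequencies contribute more than $\delta L^d/2$ with probability at most $C\eps\delta^{-2}+o(1)$.

For a resonance we have $|y_0|\leq N^{-\eta}$. By Lemma~\ref{lemfourier}, and on summing the geometric series, the term of index $mk$ in \eqref{fourier} is
\[
\frac{(-1)^dL^d}{z\,(2\pi im)^{d+1}}\Bigl(\sum_{F\parallel V}\epsilon(F)\bigl(\ee(m\theta+m\psi_F)-\ee(m\psi_F)\bigr)+O(LN^{-\eta})\Bigr).
\]
As $|z|\geq1/L$, the sum over $1\leq|m|\leq L$ is $(-1)^dL^d\bigl(W_V(\theta,\psi)/z+O(1/L)\bigr)$. The number of resonances being bounded in probability, \eqref{approx} follows.

\subsubsection{Averaging over size and position}\label{phases}
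Define
\begin{gather*}
\Phi_V(z,\theta)=\int_{\T_V}\exp\bigl(i\lambda W_V(\theta,\psi)/z\bigr)\,d\psi,\\
\Psi_V(\Lambda,\theta)=\Xi(\Lambda)\sum_{v}h(v)\bigl(\Phi_V(z(v),\theta)-1\bigr),\qquad\overline\Psi_V(\Lambda)=\int_0^1\Psi_V(\Lambda,\theta)\,d\theta .
\end{gather*}
For a cell $b=(V,t)$, let $G_b=\chi_b\Psi_V(\Lambda_b,Nk\cdot\alpha)$ if $b$ has a unique resonance $(p,k)$, and $G_b=0$ otherwise. We claim that
\begin{equation}\label{product}
\E\exp(i\lambda R)=\E\prod_b(1+G_b)+o(1).
\end{equation}

On $\mathcal G$, the product is that of the $\Phi_V(z,\theta)$ over the resonances, and it is always bounded by $1$ (see~\S\ref{switch}). By~\S\ref{typical}, we may restrict to those $\omega\in\mathcal G$ with boundedly many resonances $k_1,k_2,\dots$, each with $1/|z|$ bounded. Then $\exp(i\lambda R)$, as a function of the phases $\psi$, stays in a compact set of continuous functions on one of finitely many products of tori $\T_V$. It suffices to show that the average over $(r,x)$ of any fixed nontrivial character of this product tends to $0$, uniformly in $\omega$.

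Let the character be given by integers $m_{aF}$, and put $m_a=\sum_Fm_{aF}$ and $\xi_a=\sum_Fm_{aF}v_F$. The $(m_a,\xi_a)$ are not all zero, and the value of the character is
\[
\ee\Bigl(-x\cdot\sum_am_ak_a-r\sum_aAk_a\cdot\xi_a\Bigr).
\]
Let $(V,t)$ be the cell of $k_a$. Then $|k_a|\asymp e^{t_d}$. If $\xi_a\neq0$, then $|Ak_a\cdot\xi_a|\asymp e^{t_j}$, where $j$ is least with $\xi_a\in V_j$. By (G3), in each of the two sums the nonzero terms have different orders of magnitude. So one of the sums tends to infinity, and the Riemann--Lebesgue lemma gives \eqref{product}.

\subsubsection{Switching the factors}\label{switch}
Put $\overline G_b=\chi_b\overline\Psi_V(\Lambda_b)$ and $\mu_b=\nu(\overline\Psi_V)$. We now prove that
\begin{equation}\label{telescope}
\E\prod_b(1+G_b)=\prod_b(1+\mu_b)+o(1).
\end{equation}

Where $\Xi\neq0$, the sum defining $\Psi_V$ has at most one nonzero term. Hence $1+G_b$, $1+\overline G_b$ and $1+\mu_b$ lie in the closed unit disc, and
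\[
|G_b|,\ |\overline G_b|\leq2I_b,\qquad\mu_b\ll L^{-d}.
\]
Observe that $G_b=\chi_b\,\Xi(\Lambda_b)\sum h(Y)(\Phi_V(z(Y),Nk\cdot\alpha)-1)$, where the sum over primitive $(p,k)$ is locally finite. The derivative of a Lipschitz function vanishes almost everywhere on its zero set, so at almost every point at most one term contributes to the derivative. Since $|z|\geq1/L$ and $|k|\ll e^{t_d}$ where $h\neq0$, we find that $\Psi_V$ has Lipschitz norm $L^{O(1)}$ in both variables, and that
\begin{equation}\label{speeds}
|\overline G_b(s+\delta,A)-\overline G_b(s,A)|\leq L^{O(1)}e^{\ell_b}|\delta|,\quad
|G_b(s+\delta,A)-G_b(s,A)|\leq L^{O(1)}e^{\ell_b^*}|\delta| .
\end{equation}

Start from $\prod(1+\mu_b)$, and go through the levels of all the cells in increasing order, breaking ties arbitrarily. At $\ell_b$, switch the factor of $b$ from $1+\mu_b$ to $1+\overline G_b$. At $\ell_b^*$, switch it to $1+G_b$. There are $O(L^d)$ steps, so it is enough to show that each changes the expectation by $o(L^{-d})$, uniformly.

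Consider a step, concerning the cell $b$ at level $\ell$. The change is $\E[\Delta Z_0]$, where $\Delta$ is $\overline G_b-\mu_b$ or $G_b-\overline G_b$, and $Z_0$ is the product of the other current factors. Call $b'\neq b$ \emph{recent} if its factor has already been switched at a level in $[\ell-5\sqrt L,\ell]$. There are $O(L^{d-1/2})$ recent cells. Let $Z$ be $Z_0$ with their factors removed. By \eqref{E3},
\[
\E|\Delta(Z_0-Z)|\ll\sum_{b'\text{ recent}}\E[(I_b+L^{-d})I_{b'}]\ll L^{-d-1/2}.
\]
By \eqref{speeds}, $Z$ changes by at most $L^{O(1)}K^{-4}\leq1/K$ when $s$ is shifted by at most $Ke^{-\ell}$.

\emph{First case: $\ell=\ell_b$.} Then $Z$ is slow for $b$. By \eqref{E2} and \eqref{chione},
\[
\E[\Delta Z]=\E\bigl[\chi_bZ(\overline\Psi_V(\Lambda_b)-\mu_b)\bigr]-\mu_b\E[(1-\chi_b)Z]=o(L^{-d}).
\]

\emph{Second case: $\ell=\ell_b^*$.} Let $\omega_u=(s+ue^{-\ell},A)$ for $0\leq u\leq K$. Along this segment $w$ and $Z$ vary by $O(1/K)$. By invariance of Lebesgue measure, it suffices to show that the mean of $\Delta(\omega_u)$ over $u$ is $O(1/K)$.

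We may suppose that $\Delta\neq0$ at some point of the segment. There, $b$ has a unique resonance $(p,k)$, with vector $Y$. Along the whole segment, $\chi_b$ and $\Lambda_b$ move by only $O(Ke^{-\eta L})$. Hence
\[
\Delta(\omega_u)=\Theta\bigl(Nk\cdot f(s+ue^{-\ell})\bigr)+O(1/K),
\]
where $\Theta$ is a bounded $1$-periodic function of mean zero, with Lipschitz constant $L^{O(1)}$. Up to $O(K^2/N)$, the argument of $\Theta$ is an affine function of $u$, of slope
\[
e^{-t_d}k\cdot f'(s)=\beta_V(\omega)Y_d+o(1).
\]
This slope has modulus $\asymp1$, so the mean is $O(1/K)$. This proves \eqref{telescope}.

\subsubsection{Conclusion}
If $\Xi(\Lambda)<1$, then $\Lambda$ has two nonproportional primitive vectors at which $h_\Omega>1/2$. So $(1-\Xi)\sum_vh(v)\leq2\sum_{v\neq\pm v'}h(v)h_\Omega(v')$, which has mean $O(L^{-2d})$. We apply \eqref{siegel} and \eqref{volumes}, and use $(z,Y_1,\dots,Y_d)$ as coordinates on $\Omega$. This gives
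\[
\mu_b=\frac{2^{d-1}}{\zeta(d+1)L^d}\int_{-1/\eps}^{1/\eps}\int_0^1\!\int_{\T_V}\Bigl(\cos\frac{\lambda W_V(\theta,\psi)}z-1\Bigr)d\psi\,d\theta\,dz+O(L^{-d-1}).
\]
Now $\int_\R(\cos(a/z)-1)\,dz=-\pi|a|$. Counting the cells and comparing with \eqref{defgamma},
\[
\lim_{\eps\to0}\lim_{N\to\infty}\prod_b(1+\mu_b)=e^{-\gamma(P)|\lambda|}.
\]
Combine this with \eqref{product}, \eqref{telescope}, and \eqref{approx} for $\delta=\eps^{1/3}$. The characteristic function of $L^{-d}D_N$ tends to $e^{-\gamma(P)|\lambda|}$, which is the theorem for $n=1$.

\subsubsection{Several frequencies and polytopes}\label{several}
For general $n$, localise in the same way, with $\omega=(s_1,\dots,s_n,A_1,\dots,A_n)$. A cell now also carries a label $(i,j)$. Everything attached to it, including its flows, is formed with $s_i,A_j,r_j,x_j$, and with a real number $\lambda_{ij}$ in place of $\lambda$.

In the proofs of \eqref{E1} and \eqref{E2} the other variables are mere parameters, and Proposition~\ref{propE3} covers cells with different labels. So~\S\ref{typical} holds, with (G3) for all pairs of cells. We apply~\S\ref{reduction} to each label, obtaining sums $R_{ij}$. In~\S\ref{phases}, a nontrivial character has a frequency tending to infinity in one of the variables $x_j$ or $r_j$. In~\S\ref{switch}, when switching a cell of label $(i,j)$, we shift only $s_i$. We obtain
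\[
\E\exp\Bigl(i\sum\lambda_{ij}R_{ij}\Bigr)=\prod_b(1+\mu_b)+o(1).
\]
The right side factors over the labels, and its double limit is $\exp(-\gamma(P)\sum|\lambda_{ij}|)$. Granting the statements below, Theorem~\ref{main} is proved.\qed

\subsection{Proof of Theorem~\ref{main} -- Auxiliary statements}\label{postponed}

\subsubsection{The Fourier transform of a polytope}
\begin{lemma}\label{lemfourier}
For $\xi\in\R^d$, let $\rho_j^V$ be the length of the projection of $\xi$ to $V_j$.
\begin{enumerate}
\item One has $\widehat1_P(\xi)\ll_P\max_V\prod_j(1+\rho_j^V)^{-1}$.
\item Fix $V$, and put $y_j=\nn_j\cdot\xi$. If $y_1\neq0$ and $|y_{j+1}|\geq T|y_j|$ for $1\leq j<d$, with $T$ large, then
\[
\widehat1_P(\xi)=\frac1{(-2\pi i)^dy_1\cdots y_d}\Bigl(\sum_{F\parallel V}\epsilon(F)\,\ee(-\xi\cdot v_F)+O_P(1/T)\Bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For a face $E$, let $\mathcal I(E)=\int_E\ee(-\xi\cdot y)\,dy$, and let $\rho$ be the length of the projection of $\xi$ to the linear space parallel to $E$. If $\rho\neq0$, the divergence theorem gives
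\[
\mathcal I(E)=\frac1{-2\pi i\rho^2}\sum_{E'}(\xi\cdot\nn_{E'})\,\mathcal I(E'),
\]
where $E'$ runs over the facets of $E$, with outer normals $\nn_{E'}$. For (1), use this as long as $\rho\geq1$, and then the trivial bound.

For (2), note that a fixed vector $\xi'\in V_j\smallsetminus V_{j-1}$ has $|\xi\cdot\xi'|\asymp|y_j|$ when $T$ is large. So for every direction $V'$ we have $\rho_j^{V'}\gg|y_j|$, and even $\rho_j^{V'}\gg T|y_j|$ if $V_j'\neq V_j$. We may thus iterate the formula down to the vertices, obtaining a sum over flags. A flag of direction $V'\neq V$ contributes $O(1/T|y_1\cdots y_d|)$. A flag $F\parallel V$ contributes $\epsilon(F)\ee(-\xi\cdot v_F)\prod_jy_j/(-2\pi i(\rho_j^V)^2)$, and $(\rho_j^V)^2=y_j^2(1+O(T^{-2}))$.
\end{proof}

\subsubsection{Nonresonant frequencies}
We use the vocabulary of~\S\ref{reduction}. Here $\alpha$ is fixed, and only $A$ is averaged.

\begin{lemma}
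Let $\mathcal A\subset\SL_d(\R)$ be compact, and fix $V$. There is a constant $C$, independent of $\eps$ and $\alpha$, such that for every $\alpha$ satisfying \eqref{Dio}, as $N\to\infty$,
\begin{align}
\int_{\mathcal A}\sum_{k\neq0,\ (k,V)\text{ not large}}S_V(k)^2\,dA&\leq(C\eps+o(1))L^{2d},\label{trunc1}\\
\int_{\mathcal A}\#\{k\neq0:(k,V)\text{ is large and not regular}\}\,dA&\leq C\eps+o(1).\label{trunc2}
\end{align}
\end{lemma}
\begin{proof}
The \emph{type} $q$ of $(k,A)$ consists of the integers
\[
q_0=\lfloor\log\min(N,\|k\cdot\alpha\|^{-1})\rfloor\in[0,L],\qquad q_i=\lfloor\log(1+\rho_i)\rfloor\quad(1\leq i\leq d).
\]
We have $0\leq q_1\leq\dots\leq q_d$, $|k|\asymp e^{q_d}$, and $S_V(k)\asymp e^j$ with $j=q_0-q_1-\dots-q_d$. Let $\mathcal N(q)$ be the integral over $\mathcal A$ of the number of $k$ of type $q$. As $d\geq2$, the map $A\mapsto Ak$ is a submersion. By homogeneity and compactness, it sends the Haar measure of $\mathcal A$ to a measure of density $O(|k|^{-d})$. Therefore
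\[
\mathcal N(q)\ll e^{q_1+\dots+q_d-dq_d}\,\#\{k\neq0:|k|\ll e^{q_d},\ \|k\cdot\alpha\|\leq e^{-q_0}\}.
\]

Put $\tau=(q_0+q_d)/(d+1)$, $H=H_\alpha(\tau)$ and $\Upsilon=e^{dq_d-q_0}$. The $k$ just counted give nonzero vectors of $a_\tau\Lambda(\alpha)$ in a ball of radius $O(\Upsilon^{1/(d+1)})$. There are no such vectors unless $\Upsilon H\gg1$. There are $O(\Upsilon)$ of them if they span $\R^{1+d}$, and $O((\Upsilon H)^{d/(d+1)})$ if they lie in a hyperplane. The last bound is $O(\Upsilon)$ when $\Upsilon\geq H^d$, and is always $O(\Upsilon H)$. Call $q$ \emph{exceptional} if $H^{-1}\ll\Upsilon<H^d$. We have shown that
\[
\mathcal N(q)\ll e^{-j}\quad\text{if $q$ is not exceptional},\qquad\mathcal N(q)\ll e^{-j}H\quad\text{if it is},
\]
with constants independent of $\eps$ and $\alpha$.

For each $j$ there are $O((L+|j|)^d)$ types. So the nonexceptional types contribute to \eqref{trunc1}
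\[
\ll\sum_{e^j\ll\eps L^d}e^j(L+|j|)^d\ll\eps L^{2d}.
\]
In \eqref{trunc2} we have $e^j\gg\eps L^d$, so all $q_i\leq L$. Moreover $q_1\leq3\eta L$, or $q_{i+1}-q_i\leq3\eta L$ for some $1\leq i<d$, or $q_0\geq(1-3\eta)L$. This leaves $O(\eta L^d)$ types for each $j$, and the nonexceptional ones contribute $O(\eta/\eps)=O(\eps)$.

For the exceptional types, constants may depend on $\alpha$ and $\eps$. By \eqref{pointwise}, $|dq_d-q_0|\ll\log(2+\tau)$. Hence $\tau\ll L$ and $|dq_d-q_0|\ll\log L$. Also
\[
\sum_{i=1}^{d-1}(q_d-q_i)=j+dq_d-q_0 .
\]
So there are $O((|j|+\log L)^d)$ exceptional types with given $j$ and $\tau$. By \eqref{Dio}, the sum of $\mathcal N(q)$ over the exceptional types with given $j$ is $O(e^{-j}(|j|+\log L)^dL^{d-\kappa})$. They thus contribute $O(L^{2d-\kappa}(\log L)^d)$ to \eqref{trunc1}, and $O(L^{-\kappa}(\log L)^d)$ to \eqref{trunc2}.
\end{proof}

\subsubsection{Nondivergence of translated pieces of $\SL_d$-orbits}
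The next lemma explains why \eqref{Dio} involves only the flow $a_\tau$, which centralises $\SL_d(\R)$, and not the full diagonal group.

\begin{lemma}\label{nondiv}
Let $\mathcal A\subset\SL_d(\R)$ be compact. Uniformly in $\Lambda\in X$, in positive diagonal $y\in\SL_d(\R)$ and in $\delta>0$, the set of $A\in\mathcal A$ with $\sys(\diag(1,yA)\Lambda)<\delta$ has Haar measure $O((\delta/\sys(\Lambda)^{d+1})^c)$.
\end{lemma}
\begin{proof}
Multiplying $A$ by a scalar in $[1,2]$ changes the systole by a bounded factor. We may therefore replace $\mathcal A$ by a ball $\mathcal B$ in the space of matrices, with Lebesgue measure, such that $3^{d+1}\mathcal B\subset\GL_d(\R)$.

Each $\bigwedge^i\R^d$, $0\leq i\leq d$, is irreducible under $\GL_d(\R)$. So for a unit vector $\xi$ in it, each coordinate of $A\xi$ is a nonzero polynomial in $A$. By compactness, the supremum on $\mathcal B$ of its modulus is $\gg1$. As $\det y=1$, some coordinate is not contracted by $y$. Using $\bigwedge^i\R^{1+d}=\bigwedge^i\R^d\oplus\bigwedge^{i-1}\R^d$, we get
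\[
\sup_{A\in\mathcal B}|\diag(1,yA)\,\xi|\gg|\xi|\qquad\text{for all }\xi\in{\textstyle\bigwedge^i}\R^{1+d},
\]
uniformly in $y$. By Minkowski's theorem, every nonzero subgroup of $\Lambda$ has covolume $\gg\sys(\Lambda)^{d+1}$. We conclude by \eqref{KM}.
\end{proof}

\subsubsection{Effective equidistribution}
\begin{proposition}\label{propE1}
Estimate \eqref{E1} holds.
\end{proposition}
\begin{proof}
We may assume $\nu(\varphi)=0$ and $\Lip\varphi=1$. Let $\Lambda^-=g_{t^-}\diag(1,B_VA)\Lambda(f(s))$, so that $\Lambda_b=g_{\sigma t^\circ}\Lambda^-$. For $u\in[0,1]^d$, the map
\[
\omega\mapsto\omega_u=\Bigl(s+u_0e^{t_0^--t_d^-},\ \Bigl(\mathrm{Id}+\sum_{j=1}^{d-1}u_je^{t_j^--t_d^-}\nn_j\nn_d^{\mathsf T}\Bigr)A\Bigr)
\]
preserves the reference measure. By \eqref{taub}, it changes $w\chi_b$ by $O(e^{-\eta L/3})$. By \eqref{motion}, with $t^-$ in place of $t$,
\[
\Lambda^-(\omega_u)=\bigl(\mathrm{Id}+O(e^{-2\eta L/3})\bigr)\,U(\beta_Vu_0,u_1,\dots,u_{d-1})\,\Lambda^-(\omega).
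\]
Conjugation by $g_{\sigma t^\circ}$ multiplies the error by at most $e^{(d+1)\sigma}=e^{\eta L/3}$. Therefore
\[
\E[\chi_b\varphi(\Lambda_b)]=\E\Bigl[\chi_b\int_{[0,1]^d}\varphi\bigl(g_{\sigma t^\circ}U(\beta_Vu_0,u_1,\dots,u_{d-1})\Lambda^-\bigr)du\Bigr]+O(e^{-\eta L/3}).
\]
By \eqref{horo}, the inner integral is $O(e^{-c\sigma}\sys(\Lambda^-)^{-d-1})$. It is also bounded by $1$.

Now $g_{t^-}=\diag(1,y)a_{\tau_b}$ with $y\in\SL_d(\R)$ positive diagonal, and $\sys(a_{\tau_b}\Lambda(f(s)))\geq1/2L$ wherever $\chi_b\neq0$. By Lemma~\ref{nondiv}, applied for each such $s$,
\[
\Prob\bigl(\chi_b\neq0,\ \sys(\Lambda^-)<\delta\bigr)\ll(L^{d+1}\delta)^c .
\]
Take $\delta=e^{-c'L}$ with $c'>0$ small enough.
\end{proof}

\subsubsection{Decorrelation from slow functions}
\begin{proposition}\label{propE2}
Estimate \eqref{E2} holds.
\end{proposition}
\begin{proof}
For each $b$-flow there are a constant vector $\mathbf p\in\R^d$ and a function $\beta(\omega)$, both of modulus $\asymp1$ on the support of $w$, such that
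\begin{equation}\label{shadow}
\Lambda_b(T_u\omega)=(\mathrm{Id}+O(1/K))\,U(\beta u\mathbf p)\,\Lambda_b(\omega)\qquad(0\leq u\leq K).
\end{equation}
For the flow (I) this is \eqref{motion}, with $\beta=\beta_V$ and $\mathbf p=(1,0,\dots,0)$. For a flow (II), take $\beta=1$, $\mathbf p_0=0$ and $\mathbf p_j=e^{t_d-t_j}\nn_j\cdot\xi$. The lattice is then multiplied by $\exp(uJ')$, where $J'=\log U(\mathbf p)+O(K^{-5})$. As $U(u\mathbf p)$ and its inverse have norm $O(K)$, variation of constants gives $\exp(uJ')U(-u\mathbf p)=\mathrm{Id}+O(K^{-2})$.

Assume $\nu(\varphi)=0$ and $\Lip\varphi=1$, and let $\varphi^\sharp(\Lambda)$ be the mean of $\varphi(U(u\mathbf p)\Lambda)$ over $0\leq u\leq K^{1/4}$. Then $|\varphi^\sharp|\leq1$ and $\Lip{\varphi^\sharp}\ll K^{1/2}$. By \eqref{mixing}, $\nu(|\varphi^\sharp|^2)\ll K^{-c}$.

The flow preserves the reference measure, and up to time $K$ it changes $w$, $\chi_b$ and $Z$ by $O(1/K)$. So, by \eqref{shadow}, both $\phi=\varphi$ and $\phi=\varphi^\sharp$ satisfy
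\[
\E[\chi_bZ\phi(\Lambda_b)]=\E\Bigl[\chi_bZ\,\frac1K\int_0^K\phi(U(\beta u\mathbf p)\Lambda_b)\,du\Bigr]+O(K^{-1/2}).
\]
The inner means for $\varphi$ and for $\varphi^\sharp$ differ by $O(K^{-3/4})$. We may thus replace $\varphi$ by $\varphi^\sharp$ in \eqref{E2}. Finally, by the Cauchy--Schwarz inequality and \eqref{E1},
\[
|\E[\chi_bZ\varphi^\sharp(\Lambda_b)]|^2\leq\E[\chi_b|\varphi^\sharp|^2(\Lambda_b)]\ll K^{-c}+e^{-cL}K^{1/2}.\qedhere
\]
\end{proof}

\subsubsection{Pairs of resonances}
\begin{proposition}\label{propE3}
Estimate \eqref{E3} holds, also for the labelled cells of~\S\ref{several}.
\end{proposition}
\begin{proof}
By \eqref{E1}, $\E[I_b]\leq\E[\chi_b\varphi_1(\Lambda_b)]\ll L^{-d}$. Let $b=(V,t)$ and $b'=(V',t')$ be distinct cells. If $Z=\chi_{b'}\varphi_1(\Lambda_{b'})$ is slow for $b$, then \eqref{E2} gives
\[
\E[I_bI_{b'}]\leq\E[\chi_bZ\varphi_1(\Lambda_b)]\leq\nu(\varphi_1)\,\E[Z]+K^{-c}L^{O(1)}\ll L^{-2d}.
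\]
This applies in each of the following situations.
\begin{itemize}
\item The labels differ. If $i\neq i'$, use the flow (I). If $j\neq j'$, use the flow (II) with $\xi=e^{t_1-t_d}\nn_1$. In both cases $Z$ is invariant.
\item One has $\ell_b\geq\ell_{b'}+5\sqrt L$. Up to time $K$, the flow (I) moves $\chi_{b'}$ and $\Lambda_{b'}$ by $O(K^{-4})$.
\item Some $\xi$ has $|\xi|_b=1$ and $|\xi|_{b'}\leq K^{-5}$. The corresponding flow (II) fixes $\chi_{b'}$. Its generator acts on $\Lambda_{b'}$ through a matrix with entries $e^{t_j'-t_i'}(\nn_i'\cdot\xi)(\nn_d\cdot\nn_j')+O(|\xi|)$, which are $O(K^{-5})$.
\end{itemize}

By symmetry, there remains the case where the labels agree, $|\ell_b-\ell_{b'}|\leq5\sqrt L$, and the norms $|\cdot|_b$ and $|\cdot|_{b'}$ agree within a factor $K^5$. By the min-max principle, the numbers $e^{t_d-t_j}$ and $e^{t_d'-t_j'}$ then agree within the same factor, for each $1\leq j\leq d$. With the bound on $\ell_b-\ell_{b'}$, this gives $|t-t'|\ll\sqrt L$. For $i<j$,
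\[
|\nn_i'\cdot\nn_j|\,e^{t_d'-t_i'}\leq|\nn_j|_{b'}\leq K^5e^{t_d-t_j},
\]
so that $|\nn_i'\cdot\nn_j|\leq K^{O(1)}e^{-\eta L}$. These scalar products belong to a fixed finite set, so they vanish for large $N$. Hence $V=V'$.

Thus $\Lambda_{b'}=g\Lambda_b$, where $g=g_{t'-t}$ and its inverse have norm $K^{O(1)}$. As $t\neq t'$, a resonance of $b$ and a resonance of $b'$ are neither equal nor opposite. So $I_bI_{b'}\leq\chi_b\varphi(\Lambda_b)$, with
\[
\varphi(\Lambda)=\max_{v\neq\pm v'}h_\Omega(v)h_\Omega(gv').
\]
We have $\Lip\varphi\leq K^{O(1)}$, and $\nu(\varphi)\ll L^{-2d}$ by \eqref{siegel}. We conclude by \eqref{E1}.
\end{proof}

\subsubsection{Nondegenerate submanifolds}
\begin{proposition}\label{nondeg}
For $d\geq2$, almost every point of a nondegenerate submanifold of $\R^d$ satisfies \eqref{Dio}.
\end{proposition}
\begin{proof}
We work on a ball of parameters where \eqref{KMmanifold} holds. There is then $a\in(0,1)$ such that $\int H_{f(s)}(\tau)^a\,ds$ is bounded for $\tau\geq0$. Let $\delta>0$. By Fubini's theorem, $\int_1^\infty H_{f(s)}(\tau)^a\tau^{-1-\delta}d\tau$ is finite for almost every $s$. For such $s$ we have $\int_0^TH_{f(s)}^a\ll T^{1+\delta}$.

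Suppose that $(p,k)$ gives a nonzero vector of $a_\tau\Lambda(\alpha)$ of length $\rho<1$. Then $0<|k|\leq e^\tau$ and $|k|^d|k\cdot\alpha+p|\leq\rho^{d+1}$. So \eqref{groshev} gives $H_{f(s)}(\tau)\ll(1+\tau)^{1+\delta}$ for almost every $s$. Altogether
\[
\int_0^TH_{f(s)}\ll T^{(1+\delta)(1-a)}\,T^{1+\delta},
\]
and the total exponent is less than $2$ when $\delta$ is small.
\end{proof}

\appendix
\section{Review of results on the space of lattices}

We gather the published results used above, in the form in which we need them. Recall that $d+1\geq3$.

\subsection{Mean values}
Let $h_1,h_2$ be nonnegative measurable functions on $\R^{1+d}$. The formulas of Siegel~\cite{Sie} and Rogers~\cite{Rog} for primitive vectors (see also~\cite[\S2.2]{DF}) read
\begin{equation}\label{siegel}
\int_X\sum_vh_1(v)\,d\nu=\frac{\int h_1}{\zeta(d+1)},\qquad
\int_X\sum_{v\neq\pm v'}h_1(v)h_2(v')\,d\nu=\frac{\int h_1\int h_2}{\zeta(d+1)^2}.
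\end{equation}

\subsection{Mixing and expanding horospheres}
Let $\nu(\varphi)=0$. For all $g\in\SL_{d+1}(\R)$,
\begin{equation}\label{mixing}
\int_X\varphi(g\Lambda)\overline{\varphi(\Lambda)}\,d\nu(\Lambda)\ll|g|^{-c}\Lip\varphi^2 .
\end{equation}
For $\sigma\geq0$, $\Lambda\in X$, and $\beta$ in a fixed compact subset of $\R\smallsetminus\{0\}$,
\begin{equation}\label{horo}
\int_{[0,1]^d}\varphi\bigl(g_{\sigma t^\circ}U(\beta u_0,u_1,\dots,u_{d-1})\Lambda\bigr)\,du\ll e^{-c\sigma}\sys(\Lambda)^{-d-1}\Lip\varphi .
\end{equation}
Here $g_{\sigma t^\circ}=\diag(e^\sigma,\dots,e^\sigma,e^{-d\sigma})$, whose expanding horospherical subgroup is $U(\R^d)$.

With Sobolev norms, \eqref{mixing} is~\cite[Corollary~3.5]{KM99}. One passes to Lipschitz norms by convolving $\varphi$ with a bump function of radius $\rho$ on the group. This changes $\varphi$ by $O(\rho\Lip\varphi)$ and gives Sobolev norms $\rho^{-O(1)}\Lip\varphi$. One takes for $\rho$ a small power of $1/|g|$.

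For \eqref{horo}, take $\rho=e^{-c\sigma}$ with $c$ small. We may assume $\rho$ small compared with $\sys(\Lambda)^{d+1}$, the bound being trivial otherwise. Smooth $\varphi$ as above, and convolve the indicator function of the cube with a bump function of radius $\rho$. Then apply~\cite[Theorem~2.3]{KM12} to each translate of the bump function. The required injectivity radius is provided by~\cite[Proposition~3.5]{KM12}, and the proof of that theorem bounds its constant by the sum of a Lipschitz and a Sobolev norm of the test function.

\subsection{Quantitative nondivergence}
Let $\mathcal B$ be a Euclidean ball, and let $g\colon3^{d+1}\mathcal B\to\GL_{d+1}(\R)$ be a polynomial map on the concentric dilate. Let $0<\rho\leq1/(d+1)$. Suppose that, for every nonzero subgroup $\Gamma$ of $\Z^{d+1}$, the supremum over $u\in\mathcal B$ of the covolume of $g(u)\Gamma$ is at least $\rho$. Then
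\begin{equation}\label{KM}
\vol\{u\in\mathcal B:\sys(g(u)\Z^{d+1})<\delta\}\ll(\delta/\rho)^c\vol(\mathcal B),
\end{equation}
with constants depending only on the dimensions and the degree. This is~\cite[Theorem~5.2]{KM98}, or~\cite[Theorem~6.2]{BKM}, for polynomial maps.

\subsection{Approximation on nondegenerate submanifolds}
Let $f$ parametrise a nondegenerate submanifold. By~\cite[Proposition~2.3]{KM98}, almost every parameter is the centre of a ball $\mathcal B$ such that, for some $c>0$,
\begin{equation}\label{KMmanifold}
\vol\{s\in\mathcal B:\sys(a_\tau\Lambda(f(s)))<\delta\}\ll\delta^c\qquad\text{uniformly in }\tau\geq0,\ \delta>0 .
\end{equation}
By the convergence case of the Khintchine--Groshev theorem~\cite{BKM,Ber}, for every $\delta>0$ and almost every $s$,
\begin{equation}\label{groshev}
|k|^d\,\|k\cdot f(s)\|\gg(\log(2+|k|))^{-1-\delta}\qquad\text{for all }k\in\Z^d\smallsetminus\{0\}.
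\end{equation}

\end{document}
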